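\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}

\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\br}{\mathbf{r}}

\title{Three-point patterns in product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
H\k{a}z\l a, Holenstein, and Mossel asked the following. Let $P$ be a distribution on $\Omega^\ell$ with equal marginals and positive diagonal. Must every dense subset of $\Omega^n$ contain a $P^n$-random $\ell$-tuple with probability bounded away from zero? They settled the case $\ell=2$. We show that the answer is yes for $\ell=3$. In particular, a dense subset of $\Z_m^n$ contains a positive proportion of the progressions $x,x+d,x+2d$ with $d\in\{0,1\}^n$.
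\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a counting problem in product spaces, raised by H\k{a}z\l a, Holenstein, and Mossel \cite{HHM}. We need a little notation to state it. Let $\Omega$ be a finite alphabet. A {\em pattern} is a probability distribution $P$ on $\Omega^\ell$. Take $n$ independent samples from $P$ and read their $j$-th entries as a word $X_j\in\Omega^n$. The distribution of $(X_1,\dots,X_\ell)$ is denoted by $P^n$. For example, if $P$ is uniform on the three-term progressions of $\Z_3$, then $P^n$ is uniform on those of $\Z_3^n$.

A {\em density} theorem finds one configuration in a dense set, while a {\em counting} theorem finds a positive proportion of all configurations. In the example above the second follows from the first by averaging over small subspaces. For a general pattern no such deduction is known. We state the question of \cite{HHM} as a conjecture.

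\begin{conjecture}[Same-set hitting]\label{conj}
Let $P$ be a pattern whose marginals are all equal to $\pi$, and suppose that $P(a,\dots,a)>0$ for every $a\in\Omega$. Then for every $\delta>0$ there is a $c>0$ such that, for all $n$, every $A\subset\Omega^n$ with $\pi^n(A)\geq\delta$ satisfies $P^n(A^\ell)\geq c$.
\end{conjecture}

Neither hypothesis can simply be dropped.

\medskip
\noindent
{\bf Construction:} If $\pi(a)>0$ but $P(a,\dots,a)=0$, then the set $A$ of words beginning with $a$ has $P^n(A^\ell)=0$. Next let $P$ be uniform on $\{000,111,222,012\}$, and let $A$ consist of the words with at least $3n/8$ zeros. Then $X_1\in A$ with probability tending to one, and $X_2\in A$ with probability tending to zero.

\medskip
It is instructive to see how far averaging goes. Let $\ell=3$, and let $Q_0$ be the distribution of $(a,a,a)$, where $a$ has distribution $\pi$. A pattern as in the conjecture is an interior point of a segment
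$$P_t=(1-t)Q_0+tQ_1,\qquad 0\leq t\leq1,$$
where $Q_1$ is another pattern with all marginals equal to $\pi$.

\begin{claim}\label{some}
For every $\delta>0$ there is an integer $k$ with the following property. If $\pi^n(A)\geq\delta$, then $P_t^n(A^3)\geq 4^{-k}\delta/2$ for some $t\in\{\frac1{k+1},\dots,\frac k{k+1}\}$.
\end{claim}

By the density Hales--Jewett theorem \cite{FK} there is a $k$ such that every subset of $\{1,2,3\}^k$ of density at least $\delta/2$ contains a combinatorial line. Independently for each $i\leq n$, choose a uniform label $l_i\in\{0,\dots,k\}$ and a triple $p_i$ from $Q_1$. For $w\in\{1,2,3\}^k$ put $w_0=1$, and let $X^w$ be the word whose $i$-th letter is $p_i(w_{l_i})$. Each $X^w$ has distribution $\pi^n$. So with probability at least $\delta/2$ the set $\{w:X^w\in A\}$ has density at least $\delta/2$ and contains a line. There are fewer than $4^k$ lines, and the three words of a fixed line with $d$ wildcards have distribution $P^n_{d/(k+1)}$. \qed

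\medskip
The value of $t$ in the claim depends on $A$, and the whole difficulty is to prescribe it. A basic instance, which for $m=3$ is left open in \cite{HHM}, is the following.

\begin{problem}\label{prob}
Does every $A\subset\Z_m^n$ of density $\delta$ contain $x,x+d,x+2d$ for at least $c(m,\delta)(2m)^n$ pairs $(x,d)\in\Z_m^n\times\{0,1\}^n$?
\end{problem}

There are several partial results. In \cite{HHM} the conjecture is proved for $\ell=2$, and for patterns of correlation less than one. The latter condition fails when a point is determined by the others, as in a progression. H\k{a}z\l a \cite{Ha} solved Problem \ref{prob} for sets invariant under permutations of the coordinates. Bhangale, Khot, Liu, and Minzer \cite{BKM1,BKLM} found effective density bounds for the existence of progressions with restricted differences; see also the survey \cite{Mi}. Their theory applies to counting when the support of the pattern is pairwise connected and has no embedding in the integers \cite{BKM2}. This includes differences in $\{0,1,2\}^n$ over a prime field, and we claim no novelty for that case. It excludes Problem \ref{prob}: for a primitive cube root of unity $\omega$, the identity $\omega^x+\omega\cdot\omega^{x+d}+\omega^2\cdot\omega^{x+2d}=0$ holds for $d=0,1$, and it gives such an embedding.

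\section{Main result}

We prove Conjecture \ref{conj} for every pattern of three points. We do not settle it for $\ell\geq4$.

\begin{theorem}[Same-set hitting for three points]\label{main}
Let $P$ be a distribution on $\Omega^3$ whose marginals are all equal to $\pi$, with $P(a,a,a)>0$ for every $a\in\Omega$. For every $\delta>0$ there is a $c=c(P,\delta)>0$ such that, for all $n$, every $A\subset\Omega^n$ with $\pi^n(A)\geq\delta$ satisfies $P^n(A^3)\geq c$.
\end{theorem}

This answers Problem \ref{prob} affirmatively for every $m$. The theorem applies equally to any set of differences containing $0$, and to non-abelian patterns. For instance, if $H$ is a finite group and $G=H^n$, then every subset of $G\times G$ of density $\delta$ contains at least $c(H,\delta)|G|^3$ corners $(x,y),(gx,y),(x,gy)$.

Our starting point is Solymosi's proof of the $(7,4)$-conjecture in groups \cite{So}. He averages over the cosets of a subgroup in which the problem is tractable, encodes the configurations as cliques, and applies a removal lemma to a large family of edge-disjoint cliques. We use the same ingredients. Averaging over the orbits of a subgroup will show that the count is an analytic function of $t$, with bounds independent of $n$. Near a zero of a limit of these functions, the corresponding triangles are spread evenly over the edges. This takes the place of edge-disjointness, and the removal lemma then shows that there is no zero.

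Two classical tools are needed. The first is the Triangle Removal Lemma \cite{RSz}, in weighted form.

\begin{theorem}[Ruzsa--Szemer\'edi]\label{removal}
For every $\varepsilon>0$ there is a $\gamma>0$ with the following property. Let each class of a finite tripartite graph carry a probability distribution with positive weights. If three independent vertices, one from each class, form a triangle with probability less than $\gamma$, then there is a set of edges meeting every triangle which has measure at most $\varepsilon$ between any two classes.
\end{theorem}

To deduce this from the usual form, replace a vertex of weight $w$ by $\lceil Nw\rceil$ copies with $N$ large, apply the usual lemma, and delete an original edge if at least a third of its copies were deleted. The second tool is Whitney's approximation theorem, with the constant of Sendov \cite{Se}. Write
$$\nabla_\tau^NF(t)=\sum_{k=0}^N(-1)^k\binom Nk F(t+k\tau).$$

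\begin{theorem}[Whitney--Sendov]\label{whitney}
Let $F$ be a continuous real function on a compact interval $J$, and let $N\geq1$. If $|\nabla^N_\tau F(t)|\leq\varepsilon$ whenever $\tau\geq0$ and $t,t+N\tau\in J$, then $F$ is within $6\varepsilon$ of a polynomial of degree less than $N$ on $J$.
\end{theorem}

We will prove a statement which allows three different sets and makes no reference to the diagonal.

\begin{theorem}\label{change}
Let $P$ and $P'$ be distributions on $\Omega^3$ with the same support, and with the same $j$-th marginal $\pi_j$ for $j=1,2,3$. For every $\delta>0$ there is a $c>0$ such that, for all $n$ and all $A_1,A_2,A_3\subset\Omega^n$,
$$(P')^n(A_1\times A_2\times A_3)\geq\delta\quad\text{implies}\quad P^n(A_1\times A_2\times A_3)\geq c.$$
\end{theorem}

Theorem \ref{change} implies Theorem \ref{main}. Indeed, the patterns $P_t$ with $0<t<1$ all have the same support and marginals, and we apply the theorem to the finitely many choices of $P'$ given by Claim \ref{some}.

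\medskip
The analytic bounds come from an exponential sum estimate. A {\em table} $R$ is a finite nonempty set of {\em rows}, together with finitely many functions on the rows, called {\em columns}, and a {\em weight} $h:R\to\Z$. The values of a column $x$ are the {\em $x$-letters}. Write $e(\theta)=e^{2\pi i\theta}$, and let $\|\theta\|$ be the distance from $\theta$ to $\Z$. We call $R$ {\em damped} if there are a distribution $\mu$ on the rows, an integer $q\geq1$, and a $c>0$ such that
\begin{equation}\label{damp}
\left|\E_{p\sim\mu^n}\,e\Big(\theta\sum_{i=1}^nh(p_i)\Big)\prod_{\text{columns }x}f_x\big(x(p_1),\dots,x(p_n)\big)\right|\leq \exp(-c\|q\theta\|^2n)
\end{equation}
for all $n$, all real $\theta$, and all complex functions with $|f_x|\leq1$.

A {\em trade} is a pair of lists of rows $p_1,\dots,p_L$ and $p'_1,\dots,p'_L$ which give the same multiset of letters in each column. It is {\em unbalanced} if $\sum h(p_i)\neq\sum h(p'_i)$.

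\begin{theorem}\label{tables}
A table with three columns which has an unbalanced trade is damped.
\end{theorem}

We begin with the rules for handling tables. Say that $R'$ {\em maps into} $R$ if there is a map $\phi:R'\to R$ with two properties. For each column $x$ of $R$, the function $x\circ\phi$ is determined by a single column of $R'$; and $h\circ\phi-h'$ is a sum of functions of single columns of $R'$. This holds, for example, if $R'$ arises from $R$ by deleting rows, or by merging several columns into one tuple-valued column.

The {\em double} of $R$ along a set $S$ of columns has as rows the pairs $(p,p')$ which agree in $S$. Its weight is $h(p)-h(p')$, and its columns are $x(p)$ and $x(p')$ for $x\notin S$.

\begin{claim}\label{rules}
\leavevmode
\begin{itemize}
\item[(a)] If $R$ is damped, then \eqref{damp} holds for every distribution of full support, with a suitable $c>0$.
\item[(b)] If $R$ is undamped, then so are its doubles, and so is every table which maps into it.
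\item[(c)] In an undamped table, rows which agree in all columns have equal weights.
\end{itemize}
\end{claim}

\begin{proof}
(a) Suppose \eqref{damp} holds for $\mu$. A distribution of full support has the form $\varepsilon\mu+(1-\varepsilon)\mu'$ with $\varepsilon>0$. Condition on the set of coordinates which use $\mu'$, and on the rows chosen there. Applying \eqref{damp} to the other coordinates gives the bound $(1-\varepsilon+\varepsilon\exp(-c\|q\theta\|^2))^n\leq\exp(-c'\|q\theta\|^2n)$.

(b) Give $R$ the uniform distribution. Apply the Cauchy--Schwarz inequality in the values of the columns in $S$. This bounds the square of the left side of \eqref{damp} by an average of the same form for the double, with a distribution of full support. By (a), if the double is damped then so is $R$. If $R'$ maps into $R$, then an average for $R$ with distribution $\phi_*\mu$ is an average for $R'$ with distribution $\mu$. So if $R'$ is damped then so is $R$.

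(c) If the weights differ by $q\geq1$, take $\mu$ uniform on the two rows. The left side of \eqref{damp} is then at most $|\cos\pi q\theta|^n$, so the table is damped.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tables}]
We first make two observations about an arbitrary undamped table.

\medskip
\noindent{\bf Walks.} Let $x,y$ be two of its columns. A {\em walk} is a sequence of rows $p_1,\dots,p_L$ in which $p_i,p_{i+1}$ agree in $y$ for odd $i$, and in $x$ for even $i$. Rows may be repeated. Its weight is $\sum(-1)^{i-1}h(p_i)$. For odd $L$, let $W_L$ be the table of walks of length $L$, with columns $x(p_1)$, $y(p_L)$, and $z(p_i)$ for all $i$ and all other columns $z$. We show that $W_L$ is undamped.

Double along $y$, and then repeatedly along the $x$-column at the last row of the walk. This shows that the walks of length $2^k$ form an undamped table, with columns $x(p_1)$, $x(p_{2^k})$, and the $z(p_i)$. For each $y$-letter fix a row containing it. Take $2^k>L$, and extend a walk of length $L$ by repeating the row fixed for $y(p_L)$. The new columns and the change of weight depend only on $y(p_L)$. So $W_L$ maps into an undamped table.

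\medskip
\noindent{\bf Two columns.} Suppose $x,y$ are the only columns. Then
\begin{equation}\label{two}
h(p)=u(x(p))+v(y(p))
\end{equation}
for some functions $u,v$. To see this, view the rows as the edges of a bipartite multigraph on the letters, and fix an $x$-letter in each component. By Claim \ref{rules}(c) for $W_L$, all walks from this letter to a given $y$-letter $b$ have the same weight $v(b)$. (Their lengths can be made equal by repeating a row.) If $x(p)=x(p')$, appending $p,p'$ to a walk ending at $y(p)$ gives $v(y(p'))=v(y(p))-h(p)+h(p')$. Hence $h(p)-v(y(p))$ depends only on $x(p)$.

\medskip
Now suppose that $R$ has three columns $x,y,z$ and an unbalanced trade, but is undamped. We modify $R$ while keeping these properties.

\medskip
\noindent{\bf Making the table connected.} Join two rows if they agree in some column. The trade splits into trades on the components, and one of these is unbalanced. So we may assume that there is one component. Define the {\em $xy$-classes} to be the components obtained using only agreement in $x$ or $y$.

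If there is more than one $xy$-class, then two rows in different classes agree in $z$. Choose a base row in every class, including these two rows. Take a large odd $L$. For each $y$-letter $b$, choose rows $p_2(b),\dots,p_L(b)$, ending at the base row of the class of $b$, such that $p,p_2(b),\dots,p_L(b)$ is a walk whenever $y(p)=b$. If $b$ is the $y$-letter of a base row, take all of them equal to that row. Keep the rows of $R$ and the columns $x,z$, and replace $y$ and $h$ by
$$\tilde y(p)=\big(z(p_2(b)),\dots,z(p_L(b))\big),\qquad \tilde h(p)=h(p)+\sum_{i=2}^L(-1)^{i-1}h(p_i(b)),$$
where $b=y(p)$. The new table maps into $W_L$ by $p\mapsto(p,p_2(b),\dots,p_L(b))$. Here the column $y(p_L)$ depends only on the class of $p$, so it is determined by $x(p)$. Thus the new table is undamped.

Both $\tilde y$ and $\tilde h-h$ are functions of $y$. So the unbalanced trade survives, and rows which agreed in $y$ agree in $\tilde y$. In addition, the two special base rows now agree in $\tilde y$. The number of $xy$-classes has therefore decreased, and the $xz$-classes are unchanged. Repeating this, and then doing the same with $y$ and $z$ exchanged, we reach a table with one $xy$-class and one $xz$-class.

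\medskip
\noindent{\bf Two universal letters.} Fix a $y$-letter $y^*$. Replace the table by $W_L$ for a large odd $L$, with the columns $z(p_i)$ merged into one. Now every $x$-letter occurs in a row together with $y^*$. The set of $x$-letters is unchanged, and the constant walks form a copy of the old table. Hence the trade survives, and all $x$-letters still lie in one $xz$-class. Choose a $z$-letter $z^*$ in this class and repeat the construction with $y$ and $z$ exchanged. We may thus assume that for every $x$-letter $a$ there are rows $s(a)$ and $s'(a)$ with
$$x(s(a))=x(s'(a))=a,\qquad y(s(a))=y^*,\qquad z(s'(a))=z^*.$$

\medskip
\noindent{\bf Eliminating a column.} For a list of rows $\bp$, write $h(\bp)$ for its total weight, and $y(\bp),z(\bp)$ for its lists of letters. Let the rows of $R_L$ be the pairs $(\bp;\br)$ of lists of length $L$ with the same multiset of $x$-letters. The weight is $h(\bp)-h(\br)$, and the columns are $y(\bp),z(\bp),y(\br),z(\br)$. We show that $R_L$ is undamped whenever $L$ is a power of two. The table $R_1$ is the double of $R$ along $x$.

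Suppose $R_L$ is undamped. Double it along $y(\br)$, and then along both copies of $z(\br)$. A row of the resulting table $T$ consists of four rows $(\bp^{\alpha\beta};\br^{\alpha\beta})$ of $R_L$, with $\alpha,\beta\in\{0,1\}$, such that
\begin{equation}\label{square}
y(\br^{0\beta})=y(\br^{1\beta}),\qquad z(\br^{\alpha0})=z(\br^{\alpha1}).
\end{equation}
The weight is $\sum(-1)^{\alpha+\beta}(h(\bp^{\alpha\beta})-h(\br^{\alpha\beta}))$, and the columns are the $y(\bp^{\alpha\beta})$ and $z(\bp^{\alpha\beta})$.

Given a row of $R_{2L}$, cut its first list into halves $\bp^{00},\bp^{11}$ and its second into halves $\bp^{01},\bp^{10}$. Match the entries of the first list with those of the second, preserving $x$-letters. If there are $k$ matches of type $00$--$01$, then there are $k$ of type $11$--$10$, and $L-k$ of each of the types $00$--$10$ and $11$--$01$. Arrange the matches in $L$ pairs accordingly, and use each pair to fill one position of the four lists $\br^{\alpha\beta}$.
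\begin{itemize}
\item For matches of types $00$--$01$ and $11$--$10$, with letters $a$ and $b$, put $r^{00}=r^{01}=s(a)$ and $r^{11}=r^{10}=s(b)$.
\item For matches of types $00$--$10$ and $11$--$01$, with letters $a$ and $b$, put $r^{00}=r^{10}=s'(a)$ and $r^{11}=r^{01}=s'(b)$.
\end{itemize}
Then \eqref{square} holds, each $\br^{\alpha\beta}$ has the same multiset of $x$-letters as $\bp^{\alpha\beta}$, and the weights of the $\br^{\alpha\beta}$ cancel. So $R_{2L}$ maps into $T$, and it is undamped.

\medskip
To finish, merge the two $y$-columns of $R_L$, and also its two $z$-columns. By \eqref{two} there are functions $u,v$ such that
$$h(\bp)-h(\br)=u\big(y(\bp),y(\br)\big)+v\big(z(\bp),z(\br)\big)$$
on $R_L$. Take $(\bp;\br)$ to be the unbalanced trade, padded with equal rows so that its length is a power of two. Average the identity over independent reorderings of the two lists. The left side does not change. The average of the right side depends only on the multisets of $y$-letters and $z$-letters in the two lists. It is therefore the same as for the row $(\bp;\bp)$, where it is zero. Thus $h(\bp)=h(\br)$, a contradiction.
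\end{proof}

We turn to Theorem \ref{change}. We may assume $P\neq P'$. Since the supports agree, the segment between them can be extended a little in both directions. So $P=P_{t_0}$ and $P'=P_{t_1}$ with $0<t_0,t_1<1$, where $P_t=(1-t)Q_0+tQ_1$, and $Q_0,Q_1$ are distributions with marginals $\pi_1,\pi_2,\pi_3$. From now on constants may depend on $Q_0,Q_1$, but never on $n$ or on the sets and functions involved. For $f_1,f_2,f_3:\Omega^n\to[-1,1]$ put
$$\Lambda(t)=\E_{P_t^n}\,f_1(X_1)f_2(X_2)f_3(X_3).$$

\begin{claim}\label{orbits}
There are an integer $q\geq1$ and a $c>0$ such that, whenever $M\geq1$, $u,\lambda\geq0$, and $u+M\lambda\leq1$,
$$\left|2^{-M}\sum_{d=0}^M\binom Md\Lambda(u+d\lambda)e(\theta d)\right|\leq\exp(-c\|q\theta\|^2M).$$
\end{claim}

\begin{proof}
First we introduce a group. The pairs of distributions with the same three marginals form a polytope with rational vertices. Hence $(Q_0,Q_1)$ is a convex combination $\sum_{k=1}^m w_k(Q_0^k,Q_1^k)$ of such pairs, in which all probabilities are multiples of some $1/L$. Write $Q_0^k$ as the uniform distribution on a list of $L$ triples. A list for $Q_1^k$ is obtained from it by permuting the first, second, and third entries separately.

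Let $U=\{1,\dots,m\}\times\{1,\dots,L\}$, where $(k,i)$ has probability $w_k/L$. The group $\Gamma=(S_L)^m$ acts on $U$ and preserves this distribution. Let $\kappa_j(k,i)$ be the $j$-th entry of the $i$-th triple in the list for $Q_0^k$. We have found $\sigma_1,\sigma_2,\sigma_3\in\Gamma$ such that, for a random $\xi\in U$ and $\epsilon\in\{0,1\}$, the triple $(\kappa_j(\sigma_j^\epsilon\xi))_{j=1}^3$ has distribution $Q_\epsilon$.

Consider the table with rows $(\epsilon,g)\in\{0,1\}\times\Gamma$, columns $\sigma_j^\epsilon g$ for $j=1,2,3$, and weight $\epsilon$. The rows with $\epsilon=0$ and the rows with $\epsilon=1$ form an unbalanced trade. By Theorem \ref{tables} and Claim \ref{rules}(a), this table satisfies \eqref{damp} with the uniform distribution.

Now we average over the orbits of a random subgroup of $\Gamma^n$. Independently for each $i\leq n$, choose $\xi_i\in U$ and a label $l_i\in\{1,\dots,M,+,-\}$. Each of the labels $1,\dots,M$ has probability $\lambda$, and $+$ has probability $u$. Given $M$ rows $(\epsilon_l,g_l)$, put $(\epsilon_+,g_+)=(1,\mathrm{id})$ and $(\epsilon_-,g_-)=(0,\mathrm{id})$, and define
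$$X_j(i)=\kappa_j\big(\sigma_j^{\epsilon_{l_i}}g_{l_i}\xi_i\big).$$
For fixed rows with $\sum_{l=1}^M\epsilon_l=d$, the three words have distribution $P^n_{u+d\lambda}$. So the sum in the claim is the expectation of $e(\theta\sum_{l=1}^M\epsilon_l)\prod_jf_j(X_j)$ when the rows are also chosen at random. For fixed labels and fixed $\xi_1,\dots,\xi_n$, the word $X_j$ depends only on the $j$-th column of the $M$ rows. Thus \eqref{damp} applies.
\end{proof}

\begin{claim}\label{diff}
For every $t_*\in(0,1)$ there are an interval $J=[t_*-r,t_*+r]\subset(0,1)$ with $r>0$, and a constant $C_1$, such that $|\nabla_\tau^N\Lambda(t)|\leq C_132^{-N}$ whenever $N\geq1$, $\tau\geq0$, and $t,t+N\tau\in J$.
\end{claim}

\begin{proof}
For $w\in[-1,1]$ and $\theta\in[0,1]$ put
$$\psi=(1-w^2)\exp(-2c\|q\theta\|^2),\qquad \chi=(1-w)^q-e(-q\theta)(1+w)^q.$$
We have $0\leq\psi\leq1$, and $\chi=0$ wherever $\psi=1$. By compactness there is an integer $K\geq1$ such that $\psi^K|\chi|\leq1/64$ everywhere. Put $r=\min(t_*,1-t_*)/(2K+2)$, and apply Claim \ref{orbits} with
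$$M=(2K+q)N,\qquad\lambda=\tau/q,\qquad u=t-KN\lambda.$$
Since $N\tau\leq2r$, we have $u\geq0$ and $u+M\lambda\leq1$. Let $S(\theta)$ be the expression inside the absolute value in that claim. Fourier inversion and the beta integral give
$$\Lambda(u+d\lambda)=\frac{M+1}2\int_0^1\!\int_{-1}^1S(\theta)e(-\theta d)(1+w)^d(1-w)^{M-d}\,dw\,d\theta.$$
Use this for $d=KN+qk$, where $u+d\lambda=t+k\tau$. By the binomial theorem,
$$\nabla^N_\tau\Lambda(t)=\frac{M+1}2\int_0^1\!\int_{-1}^1S(\theta)e(-\theta KN)(1-w^2)^{KN}\chi^N\,dw\,d\theta.$$
As $M\geq2KN$, the integrand has modulus at most $(\psi^K|\chi|)^N$. Hence $|\nabla^N_\tau\Lambda(t)|\leq(M+1)64^{-N}\leq C_132^{-N}$.
\end{proof}

Given sets $A_1,A_2,A_3\subset\Omega^n$, an index $j$, and a word $x$ with $\pi_j^n(x)>0$, put
$$D(s,x)=P_s^n\big(A_1\times A_2\times A_3\mid X_j=x\big).$$
The marginal $\pi_j$ does not depend on $s$. So this is a polynomial in $s$, and it makes sense for complex $s$.

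\begin{claim}\label{analytic}
For every $t_*\in(0,1)$ there are $r>0$ and $C$ such that $\E_{x\sim\pi_j^n}|D(z,x)|^2\leq C^2$ for all complex $z$ with $|z-t_*|\leq r$.
\end{claim}

\begin{proof}
Take $J$ and $r$ from Claim \ref{diff}. For a real function $b$ put $F(s)=\E_x\,b(x)D(s,x)$. If $|b|\leq1$, then $F$ is one of the functions $\Lambda$. Choosing $b$ to be a suitable sign, we get $\|\nabla_\tau^ND(t,\cdot)\|_1\leq C_132^{-N}$ whenever $t,t+N\tau\in J$. The supremum norm of the same function is at most $2^N$, so
$$\|\nabla_\tau^ND(t,\cdot)\|_2\leq\sqrt{C_1}\,4^{-N}.$$

Now suppose only that $\|b\|_2\leq1$. Then $|F|\leq1$ on $J$. By Theorem \ref{whitney} there are polynomials $F_N$ of degree less than $N$ with $|F-F_N|\leq6\sqrt{C_1}\,4^{-N}$ on $J$. Bernstein's inequality says that a polynomial of degree at most $N$ which is bounded by $1$ on $[-1,1]$ is bounded at $z$ by $\max_\pm|z\pm\sqrt{z^2-1}|^N$, which is at most $3^N$ on the unit disc. Therefore
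$$|F_{N+1}(z)-F_N(z)|\leq12\sqrt{C_1}\,(3/4)^N\qquad\text{for }|z-t_*|\leq r.$$
So $F_N$ converges uniformly on this disc, and by the identity theorem the limit is $F$. It follows that $|F(z)|$ is bounded there by a constant. Finally, take $b$ proportional to the real part of $D(z,\cdot)$, and then to its imaginary part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{change}]
Given the three sets, write $g(t)=P_t^n(A_1\times A_2\times A_3)$. We encode this count by a random tripartite graph.

Split the coordinates into classes $I_1,I_2,I_3$ independently and uniformly. For every $i\in I_j$ choose a letter $a_i$ from $\pi_j$. A vertex in $V_j$ assigns to each $i\in I_j$ a triple $p_i$ in the support of $P$ whose $j$-th entry is $a_i$. For $0<s<1$, let $\nu_j^s$ be the distribution on $V_j$ with weights $\prod_{i\in I_j}P_s(p_i)/\pi_j(a_i)$. Three vertices $v_j\in V_j$ determine three words $X_1,X_2,X_3$, and $X_j$ does not depend on $v_j$. So we can define the edges as follows.
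\begin{itemize}
\item $v_2v_3$ is an edge if $X_1\in A_1$.
\item $v_1v_3$ is an edge if $X_2\in A_2$.
\item $v_1v_2$ is an edge if $X_3\in A_3$.
\end{itemize}
The triangles correspond to the triples in $A_1\times A_2\times A_3$. If we choose the graph at random and then choose $v_j$ from $\nu_j^{s_j}$, the words have distribution $P^n_{(s_1+s_2+s_3)/3}$.

Fix $t\in(0,1)$. Choose the graph, and choose the two vertices $v_l$ with $l\neq j$ from $\nu_l^t$. Let $D_j(s)$ be the $\nu_j^s$-measure of the set of vertices which complete them to a triangle. Then $D_j(s)$ is a random polynomial in $s$, it lies in $[0,1]$ for $0<s<1$, and
\begin{equation}\label{mean}
\E D_j(s)=g\Big(\frac{2t+s}3\Big).
\end{equation}
Conditionally on the partition and on all choices made outside $I_j$, it is a function of the kind in Claim \ref{analytic}, with $x=(a_i)_{i\in I_j}$. Hence there are $r$ and $C$, independent of $t$, such that
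\begin{equation}\label{bounded}
\E|D_j(z)|^2\leq C^2\qquad\text{for }|z-t_0|\leq r.
\end{equation}

\medskip
\noindent{\bf Evenly spread triangles are numerous.} For every $B\geq1$ there is a $\rho(B)>0$ such that
\begin{equation}\label{spread}
\text{if }g(t)>0\text{ and }\E D_j(t)^2\leq B^2g(t)^2\text{ for }j=1,2,3,\text{ then }g(t)\geq\rho(B).
\end{equation}
To prove this, take $\gamma$ from Theorem \ref{removal} with $\varepsilon=1/(18B^2)$, and weight the classes by $\nu_j^t$. In a graph with triangle probability less than $\gamma$, delete the edges given by that theorem. In any other graph delete all edges. By Markov's inequality the second case has probability at most $g(t)/\gamma$. Let $E_j$ be the event that the pair opposite $V_j$ is a deleted edge. Its probability is at most $\varepsilon+g(t)/\gamma$. Every triangle has a deleted edge, so by Cauchy--Schwarz
$$g(t)\leq\sum_{j=1}^3\E\big(D_j(t)1_{E_j}\big)\leq3Bg(t)\sqrt{\varepsilon+g(t)/\gamma}.$$
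This gives $g(t)\geq\varepsilon\gamma$, proving \eqref{spread}.

\medskip
\noindent{\bf Near a zero the triangles are evenly spread.} Suppose the theorem fails. Then there is a sequence of triples of sets whose counting polynomials satisfy $g_k(t_1)\geq\delta$ and $g_k(t_0)\to0$. By Claim \ref{analytic}, the $g_k$ are locally uniformly bounded on a connected complex neighbourhood of $(0,1)$. By Montel's theorem we may assume that they converge to an analytic function $G$. It is nonnegative on $(0,1)$, with $G(t_1)\geq\delta$ and $G(t_0)=0$. So the zero at $t_0$ has a finite order $m\geq1$, and there is a $\beta>0$ with
$$G(t)\geq\beta|t-t_0|^m$$
for all real $t$ sufficiently near $t_0$.

Fix such a $t$, with $0<\eta=|t-t_0|<r/6$, and put $s_*=3t_0-2t$. Let $D_{j,k}$ be the random polynomial $D_j$ for the $k$-th triple of sets. By \eqref{bounded} and Montel's theorem, along a subsequence the three limits
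$$H_j(z,z')=\lim_k\E\big(D_{j,k}(z)D_{j,k}(z')\big)$$
exist for $|z-t_0|,|z'-t_0|<r$. They are analytic, symmetric, and bounded by $C^2$. For real $s,s'$, equation \eqref{mean} gives
$$0\leq H_j(s,s')\leq G\Big(\frac{2t+s}3\Big)=O(|s-s_*|^m).$$
Thus the derivatives of $H_j$ in the first variable of order less than $m$ vanish at $(s_*,s')$ for real $s'$, and hence for complex $s'$. By symmetry the same holds in the second variable. So $H_j$ is divisible by $(z-s_*)^m(z'-s_*)^m$.

The closed disc of radius $r/2$ about $s_*$ lies inside the disc of radius $r$ about $t_0$. It contains $t$, since $|t-s_*|=3\eta$. The maximum principle, applied to the quotient in each variable, gives
$$H_j(t,t)\leq C^2\Big(\frac{6\eta}r\Big)^{2m}\leq B^2G(t)^2,\qquad B=1+\frac C\beta\Big(\frac6r\Big)^m.$$
The constant $B$ does not depend on $t$. As $G(t)>0$, the hypotheses of \eqref{spread} hold with $2B$ for all large $k$ in the subsequence. Therefore $G(t)\geq\rho(2B)$. This holds for every $t\neq t_0$ sufficiently near $t_0$, which contradicts $G(t_0)=0$.
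\end{proof}

We end with two comments. Because of the passage to a limit, the proof gives no explicit value of $c(P,\delta)$, and it would be interesting to have one, even for Problem \ref{prob}. Also, the restriction to three points is essential only in Theorem \ref{tables}. The other steps have direct analogues for $\ell$ points, with hypergraph removal in place of triangle removal. It may be that a table with an unbalanced trade is damped whatever the number of columns, and this would be a route to Conjecture \ref{conj} in full.

\section{Acknowledgments}

Besides the scheme of \cite{So}, the proof borrows several ideas. Random restrictions, the use of walks to enlarge a support, and the use of coordinate swaps come from the work of Bhangale, Khot, Liu, and Minzer \cite{BKM2,BKLM}. Building configurations by repeated doubling appears in \cite{HHR}, and in Manners' study of iterated Cauchy--Schwarz arguments \cite{Ma}. The idea of excluding zeros by combining analyticity with positivity was suggested by the theorem of Kishimoto and Robinson on positive holomorphic semigroups \cite{KR}. Claim \ref{some} is a standard averaging argument of Varnavides type.

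\begin{thebibliography}{99}

\bibitem{BKLM} A. Bhangale, S. Khot, Y. P. Liu, and D. Minzer, On approximability of satisfiable $k$-CSPs: VI, preprint, 2024.

\bibitem{BKM1} A. Bhangale, S. Khot, and D. Minzer, Effective bounds for restricted 3-arithmetic progressions in $\mathbb{F}_p^n$, {\em Discrete Analysis} (2024).

\bibitem{BKM2} A. Bhangale, S. Khot, and D. Minzer, On approximability of satisfiable $k$-CSPs: IV and V, {\em Proceedings of STOC} 2024 and 2025.

\bibitem{FK} H. Furstenberg and Y. Katznelson, A density version of the Hales--Jewett theorem, {\em J. Anal. Math.} 57 (1991), 64--119.

\bibitem{Ha} J. H\k{a}z\l a, On arithmetic progressions in symmetric sets in finite field model, {\em Electron. J. Combin.} 27 (2020).

\bibitem{HHM} J. H\k{a}z\l a, T. Holenstein, and E. Mossel, Product space models of correlation: between noise stability and additive combinatorics, {\em Discrete Analysis} (2018).

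\bibitem{HHR} J. H\k{a}z\l a, T. Holenstein, and A. Rao, Forbidden subgraph bounds for parallel repetition and the density Hales--Jewett theorem, preprint, 2016.

\bibitem{KR} A. Kishimoto and D. W. Robinson, Subordinate semigroups and order properties, {\em J. Austral. Math. Soc. Ser. A} 31 (1981), 59--76.

\bibitem{Ma} F. Manners, True complexity and iterated Cauchy--Schwarz, preprint, 2021.

\bibitem{Mi} D. Minzer, The lens of abelian embeddings, arXiv:2602.22183.

\bibitem{RSz} I. Z. Ruzsa and E. Szemer\'edi, Triple systems with no six points carrying three triangles, {\em Colloq. Math. Soc. J\'anos Bolyai} 18 (1978), 939--945.

\bibitem{Se} Bl. Sendov, On the theorem and constants of H. Whitney, {\em Constr. Approx.} 3 (1987), 1--11.

\bibitem{So} J. Solymosi, The $(7,4)$-conjecture in finite groups, {\em Combin. Probab. Comput.} 24 (2015), 680--686.

\end{thebibliography}

\end{document}
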